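\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\T{\mathbb T}
\def\CM{\mathcal M}\def\CN{\mathcal N}\def\CG{\mathcal G}
\def\CC{\mathcal C}\def\CI{\mathcal I}\def\NT{\widetilde{\mathcal N}}
\def\tr{\operatorname{tr}}\def\eps{\varepsilon}\def\d{\mathrm d}

\begin{document}
\title{\bf Invariant Subspaces and Lidskii's Theorem\\
in a General von Neumann Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We extend the spectral theory of Brown, Haagerup and Schultz to von
Neumann algebras without a trace. For an arbitrary von Neumann algebra $\CM$
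and $0<p<\infty$, every $x\in L^p(\CM)$ has a spectral distribution $\nu_x$ on
the unit circle, and every Borel subset of the circle determines an invariant
projection in $\CM$ which splits $\nu_x$. The sequence $|x^n|^{1/n}$ converges
in norm. For $p=1$, that is for normal functionals, the first moment of $\nu_x$
is $\tr(x)$, and its total mass is the infimum of the norms in the similarity
orbit of $x$. As applications we obtain a Connes--St\o rmer theorem for
non-positive functionals on III$_1$-factors, and a criterion for a bounded
operator in any von Neumann algebra to have a hyperinvariant subspace.
\end{abstract}

\section{Introduction}

Let $x$ be an operator affiliated with a von Neumann algebra. A projection $P$
in the algebra is called \emph{$x$-invariant} if $(1-P)xP=0$. For matrices, the
eigenvalues govern the invariant projections, the growth of the powers, the
trace and the similarity orbit. When there is a semifinite trace, the eigenvalues
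are replaced by the \emph{Brown measure}, and Brown \cite{Br} used it to extend
Lidskii's trace formula \cite{Li}. Haagerup and Schultz \cite{HS2} proved that an
operator $T$ in a II$_1$-factor has an invariant projection for every Borel part
of its Brown measure, and that $|T^n|^{1/n}$ converges strongly. They also showed
that $T$ can be brought arbitrarily close to normality by similarities.

All of this rests on the trace. The purpose of this paper is to establish such a
theory for every von Neumann algebra $\CM$, the case of interest being type III.
We work in Haagerup's spaces $L^p(\CM)$, which take the place of the Schatten
classes (cf.\ \cite{Ha}, \cite{Te}). Let $\CN$ be the crossed product of $\CM$ by
a modular group. It carries a dual action $\theta$ of $\R$ with fixed point
algebra $\CM$, and a trace $\tau$ with $\tau\circ\theta_s=e^{-s}\tau$. With $\NT$
denoting the algebra of $\tau$-measurable operators,
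\[
L^p(\CM)=\{x\in\NT\mid \theta_s(x)=e^{-s/p}x \text{ for all } s\in\R\}.
\]
There is a functional $\tr$ on $L^1(\CM)$ such that $x\mapsto\tr(x\,\cdot\,)$
identifies $L^1(\CM)$ with $\CM_*$, and $\|x\|_p^p=\tr(|x|^p)$.

For $x\in L^p(\CM)$ and a Borel subset $B$ of the unit circle $\T$, put
\begin{equation}\label{defnu}
\nu_x(B)=\sup\tau(E).
\end{equation}
Here $E$ runs over the $x$-invariant projections in $\CN$ of finite trace for
which the Brown measure of $xE$, relative to $E\CN E$, is concentrated on
$\{r\zeta\mid r>1,\ \zeta\in B\}$. For a Schatten class operator with eigenvalues
$\lambda_j\ne0$, this gives $\sum_j|\lambda_j|^p\delta_{\lambda_j/|\lambda_j|}$.
Our principal result is the following.

\begin{mainthm}\label{main}
Let $\CM$ be any von Neumann algebra, let $0<p<\infty$, and let
$x\in L^p(\CM)$. Then $\nu_x$ is a finite measure, and:
\begin{itemize}
\item[(i)] For every Borel set $B\subseteq\T$ there is a smallest $x$-invariant
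projection $P=P_x(B)\in\CM$ such that $\nu_{(1-P)x}(B)=0$. It is invariant under
every element of $\NT$ which commutes with $x$, and
\[
\nu_{xP}=\nu_x|_B,\qquad \nu_{(1-P)x}=\nu_x|_{\T\setminus B}.
\]
\item[(ii)] $|x^n|^{1/n}$ converges in $L^p(\CM)$, and
$\nu_x(\T)=\lim_n\|x^n\|_{p/n}^{p/n}\le\|x\|_p^p$.
\item[(iii)] If $p$ is an integer, then
$\tr(x^p)=\int_\T\zeta^p\,\d\nu_x(\zeta)$.
\item[(iv)] If $p=1$, then
$\nu_x(\T)=\inf\{\|SxS^{-1}\|_1\mid S\in\CM\text{ invertible}\}$.
\end{itemize}
\end{mainthm}

In particular, $x$ has a non-trivial invariant projection in $\CM$ whenever the
support of $\nu_x$ contains two points. This condition cannot be dropped
(cf.\ Remark~\ref{examples}).

Connes and St\o rmer \cite{CS} proved that any two normal states on a
III$_1$-factor with separable predual are approximately unitarily equivalent.
The Main Theorem leads to a counterpart for arbitrary normal functionals.

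\begin{thm}\label{cs}
Let $\CM$ be a III$_1$-factor with separable predual, and let $x\in L^1(\CM)$.
The norm closure of $\{SxS^{-1}\mid S\in\CM\text{ invertible}\}$ contains every
$y\in L^1(\CM)$ with $y^*y=yy^*$ and $\nu_y=\nu_x$. Such $y$ have the least norm
in this closure.
\end{thm}

There is also a consequence for bounded operators. Recall that a closed subspace
is \emph{hyperinvariant} for $T$ if it is invariant under every bounded operator
commuting with $T$. In the next theorem $\varphi$ need not be positive.

\begin{thm}\label{bounded}
Let $\CM\subseteq B(\mathcal H)$ be any von Neumann algebra, let $T\in\CM$, and let
$\varphi\in\CM_*$ satisfy $\varphi(TS)=\varphi(ST)$ for all $S\in\CM$. Then either
$T$ has a non-trivial hyperinvariant subspace, or there is a $\lambda\in\C$ such
that $\varphi(T^k)=\lambda^k\varphi(1)$ for all $k\geq1$.
\end{thm}

Some hypothesis is needed in any theorem of this kind. OpenAI \cite{O} constructed
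an operator in the hyperfinite II$_1$-factor without non-trivial invariant
projections, and Chan \cite{Ch} found one in every factor of type II or III with
separable predual.

The closest earlier work concerns tracial algebras. Dykema, Sukochev and Zanin
\cite{DSZ} extended the subspaces of \cite{HS2} to log-integrable operators
affiliated with a finite algebra. Bowen, Hayes and Lin \cite{BHL} proved a limit
theorem for invertible cocycles in semifinite algebras by geometric methods.
Spectral formulas for singular traces were obtained in \cite{AS} and \cite{DK}.
Since $\tr$ behaves like a Dixmier trace on $\CN$, part (iii) is a close relative
of those formulas, although our proof is different. We are not aware of earlier
versions of (i), (ii) or (iv) for algebras of type III.

The limits of our results should be stated. They do not attach a spectral
distribution to a bounded operator in a type III algebra by itself. We prove (iv)
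for $p=1$ only, and we do not write $x$ as the sum of a normal and a
quasinilpotent element of $L^p(\CM)$.

\medskip
The construction starts from the decreasing limit
\[
Y=\lim_{n\to\infty}\Big(\sum_{k=0}^nx^k(x^k)^*\Big)^{-1}.
\]
Such sums go back to Rota \cite{Ro}, and their inverses obey the Riccati recursion
of linear filtering \cite{Ka}. After some preparations in section~2, we show in
section~3 that the kernel of $Y$ has finite trace and carries the part of $x$ which
does not decay. In section~4 we pass to arbitrary Borel sets. This also gives the
subspaces of \cite{HS2} without free probability or ultrapowers.

The dual action dilates the resulting planar measure. The projections belonging
to cones therefore lie in $\CM$, which yields (i) in section~5. Section~6 contains
the proof of (ii). In section~7 we obtain (iii) by comparing the construction at
two scales. Section~8 treats (iv) and Theorem~\ref{cs}. The difficulty there is
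that the natural similarities are affiliated with $\CN$ and not with $\CM$.
Theorem~\ref{bounded} is proved in section~9.

\section{Some results on determinants of measurable operators}

In sections 2--4, $\CN$ is any von Neumann algebra with a faithful normal
semifinite trace $\tau$. We call a projection \emph{finite} if its trace is finite.
Convergence in $\NT$ means convergence in measure, and $\ell(a)$ is the range
projection of $a$.

We write $s_t(a)$, $t>0$, for the singular numbers of $a\in\NT$, and we use their
standard properties from \cite{FK}. In particular,
\[
s_{t+u}(ab)\le s_t(a)s_u(b),\qquad s_{t+u}(a+b)\le s_t(a)+s_u(b),
\]
and $a_n\to a$ implies $s_t(a_n)\to s_t(a)$ for almost every $t$. A sequence is
\emph{bounded in measure} if $\sup_ns_t(a_n)<\infty$ for every $t>0$. Put
\[
L(a)=\tau(\log^+|a|)=\int_0^\infty\log^+s_t(a)\,\d t,\qquad
f(a)=\tau(\log(1+a^*a)).
\]
Let $\CG$ be the set of invertible $g\in\NT$ with $L(g)+L(g^{-1})<\infty$, and put
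\[
D(g)=\tau(\log|g|)=L(g)-L(g^{-1}),\qquad (g\in\CG).
\]
If $\tau(1)=1$, then $D$ is the logarithm of the Fuglede--Kadison determinant, which
is multiplicative on log-integrable operators by \cite[Section~2]{HS1}.

\begin{lemma}\label{det}
\begin{itemize}
\item[(i)] $L(ab)\le L(a)+L(b)$ for all $a,b\in\NT$.
\item[(ii)] $\CG$ is a group, and $D(gh)=D(g)+D(h)$.
\item[(iii)] If $0\le g\le k\le h$ and $g,h\in\CG$, then $k\in\CG$ and $D(g)\le D(k)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose the right-hand side is finite, and let $\kappa>1$. Put
$a_1=\max(|a|/\kappa,1)$ and $b_1=\max(|b^*|/\kappa,1)$. Then
$ab/\kappa^2=a_0a_1b_1b_0$ with contractions $a_0,b_0$. Both $a_1$ and $b_1$ equal
$1$ off a finite projection, and $(a_1b_1)^{-1}$ is a contraction. Hence, by the
finite case,
\[
L(ab/\kappa^2)\le L(a_1b_1)=D(a_1b_1)=D(a_1)+D(b_1)\le L(a)+L(b).
\]
Now let $\kappa\to1$.

(ii) By (i), $\CG$ is a group, and multiplying an element of $\CG$ on either side by
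$g'\in\CG$ changes $D$ by at most $2\tau(|\log|g'||)$. By polar decomposition we may
assume $g,h\ge0$. Let $g_n$ equal $g$ where $1/n<|\log g|<n$, and $1$ elsewhere.
Define $h_n$ likewise. Then $gh=g_n'g_nh_nh_n'$, where $\log g_n'$ and $\log h_n'$
tend to $0$ in $L^1(\CN,\tau)$. The finite case applies to $g_nh_n$, and we let
$n\to\infty$.

(iii) Singular numbers are monotone, and $h^{-1}\le k^{-1}\le g^{-1}$.
\end{proof}

\begin{lemma}\label{closed}
Let $g_n\in\CG$ and $g_n\to g$. Suppose that $D(g_n)\ge d>-\infty$ and
$s_t(g_n)\le1+s_t(x)^2$ for all $n$ and $t$, where $f(x)<\infty$. Then $g\in\CG$,
$g_n^{-1}\to g^{-1}$, and $D(g)\ge d$.
\end{lemma}

\begin{proof}
We have $L(g_n^{-1})\le L(g_n)-d\le f(x)-d$. Since $s_t(a)\le e^{L(a)/t}$, the
inverses are bounded in measure. The identity
$g_m^{-1}-g_n^{-1}=g_m^{-1}(g_n-g_m)g_n^{-1}$ shows that they form a Cauchy sequence,
and their limit is an inverse of $g$. By dominated convergence $L(g_n)\to L(g)$, so
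Fatou's lemma gives $L(g^{-1})\le L(g)-d$.
\end{proof}

\section{Constructing an invariant projection}

Let $x\in\NT$ satisfy $f(x)<\infty$. Put $W_n=\sum_{k=0}^nx^k(x^k)^*$ and
$Y_n=W_n^{-1}$. The $Y_n$ are positive contractions, and they decrease strongly to an
operator $Y=Y(x)$. Let $F=F(x)$ be the kernel projection of $Y$.

\begin{thm}\label{riccati}
\begin{itemize}
\item[(a)] $\tau(1-Y)<\infty$. Hence $F$ is finite, and $Z=(Y+F)^{-1/2}\in\NT$.
\item[(b)] $F$ is $x$-invariant, and $c=c(x)=Y^{1/2}xZ$ is a contraction with $cF=0$
and $Y^{1/2}x=cY^{1/2}$. The sequence $(1-F)x^n$ is bounded in measure.
\item[(c)] $xF$ is invertible in $F\NT F$, $L((xF)^{-1})<\infty$, and
$\frac1nL((xF)^{-n})\to0$.
\end{itemize}
\end{thm}

\begin{proof}
Put $A_n=Y_n+x^*x$. Suppose that $W_n\in\CG$, as is the case for $n=0$. Then
$A_n\in\CG$, because $Y_n\le A_n\le1+x^*x$. With $b=xW_n^{1/2}$ we have
\[
1+bb^*=W_{n+1},\qquad 1+b^*b=W_n^{1/2}A_nW_n^{1/2}.
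\]
Since $f(b)=f(b^*)$, it follows that $W_{n+1}\in\CG$ and
$D(W_{n+1})=D(W_n)+D(A_n)$. The $W_n$ increase and the $A_n$ decrease. Therefore
$D(A_n)$ decreases to a number $d\ge0$, and
\begin{equation}\label{entropy}
D(W_n)=nd+o(n).
\end{equation}

(a) We have $\tau((1-A_n)_+)\le L(A_n^{-1})\le L(A_n)\le f(x)$. Moreover
$0\le1-Y_n\le(1-A_n)_++x^*x$, so
\[
s_{2t}(1-Y_n)\le s_t((1-A_n)_+)+\min(1,s_t(x)^2).
\]
Thus $\tau(1-Y_n)$ is bounded. By normality, $\tau(1-Y)<\infty$ and
$\tau(Y_n-Y)\to0$. In particular $Y_n\to Y$ in measure, $F$ is finite, and
\begin{equation}\label{small}
\tau(1_{(0,\delta)}(Y))\to0\quad\text{as }\delta\to0.
\end{equation}
This proves (a).

(b) By Lemma~\ref{closed}, $A=Y+x^*x$ belongs to $\CG$, $A_n^{-1}\to A^{-1}$, and
$D(A)\ge d$. Inverting $W_{n+1}=1+xW_nx^*$ gives $Y_{n+1}=1-xA_n^{-1}x^*$. Hence
\begin{equation}\label{ric}
Y=1-xA^{-1}x^*.
\end{equation}
It follows that $Yx=xA^{-1}Y$ and $x^*Yx=Y-YA^{-1}Y\le Y$. The first identity gives
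$YxF=0$. So $F$ is invariant, $cF=0$, and $cY^{1/2}=Y^{1/2}x$. The second gives
$c^*c\le ZYZ\le1$. Finally, $(1-F)x^n=Zc^nY^{1/2}$.

(c) Put $v=xA^{-1/2}$ and $V_\eps=\eps+(1-\eps)Y$, where $0<\eps<1$. By \eqref{ric},
\[
1-(1-\eps)vv^*=V_\eps,\qquad 1-(1-\eps)v^*v=A^{-1/2}(Y+\eps x^*x)A^{-1/2}.
\]
Here $vv^*=1-Y$ is an integrable contraction, so both operators lie in $\CG$, and $D$
takes the same value on them. Consequently
\[
B_\eps=V_\eps^{-1/2}(Y+\eps x^*x)V_\eps^{-1/2}\in\CG,\qquad D(B_\eps)=D(A)\ge d.
\]
By \eqref{small}, the contractions $YV_\eps^{-1}$ and $\eps^{1/2}V_\eps^{-1/2}$ tend
in measure to $1-F$ and $F$ as $\eps\to0$. Hence $s_t(B_\eps)\le1+s_t(x)^2$, and
$B_\eps\to g^*g$, where $g=xF+(1-F)$. By Lemma~\ref{closed}, $g^*g\in\CG$ and
$D(g^*g)\ge d$. As $F$ is finite, $xF$ is then invertible in $F\NT F$. Thus $g\in\CG$
and $2D(g)\ge d$.

Finally, $2L(g^n)\le2L(x^n)\le D(W_n)$. Together with \eqref{entropy} this gives
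\[
2L(g^{-n})=2L(g^n)-2nD(g)\le D(W_n)-nd=o(n).\qedhere
\]
\end{proof}

\section{Spectral subspaces of a measurable operator}

Let $E$ be a finite projection, and suppose that $y=ExE$ satisfies $L(y)<\infty$. We
denote by $\beta(x,E)$ the Brown measure of $y$ relative to $E\CN E$, normalized to
have mass $\tau(E)$. We need the following facts from \cite{Br} and
\cite[Section~2]{HS1}.
\begin{itemize}
\item[(B1)] If $E_1\le E$ is $y$-invariant, then $\beta(x,E)=\beta(x,E_1)+\beta(x,E-E_1)$.
\item[(B2)] The Brown measures of $\kappa y+\lambda$, $y^*$ and $y^n$ are the images of
that of $y$ under the corresponding maps of $\C$. The same holds for $y^{-1}$, if it
exists and $L(y^{-1})<\infty$.
\item[(B3)] $\int\log|z|\,\d\beta(x,E)=\tau(\log|y|)$, computed in $E\CN E$, and
$\int\log^+|z|\,\d\beta(x,E)\le L(y)$.
\item[(B4)] If $y$ is bounded, then $\tau(y)=\int z\,\d\beta(x,E)$.
\end{itemize}
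By (B2), (B3) and Theorem~\ref{riccati}(c),
\begin{equation}\label{outside}
\beta(x,F(x))\text{ is concentrated on }\{|z|\ge1\}.
\end{equation}
We measure the growth of a sequence in $\NT$ by
\[
\rho(a_n)=\sup_{t>0}\ \limsup_{n\to\infty}s_t(a_n)^{1/n}.
\]
Then $\rho(a_nb_n)\le\rho(a_n)\rho(b_n)$ when both factors are finite. If
$\rho(a_n)<1$, then $a_n\to0$.

\subsection*{First case: corners of finite trace.}

\begin{lemma}\label{radius}
Let $E$ be finite, let $y\in E\NT E$ with $L(y)<\infty$, and let $r>0$.
\begin{itemize}
\item[(i)] $\beta(y,E)$ is concentrated on $\{|z|\le r\}$ if and only if $\rho(y^n)\le r$.
\item[(ii)] If it is concentrated on $\{|z|\ge r\}$, then $y$ is invertible in $E\NT E$
and $\rho(y^{-n})\le1/r$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $r=1$. Suppose $\rho(y^n)\le1$. For $K>1$ and $t>0$, splitting the integral
which defines $L$ at $t$ gives
\[
L(y^n)\le nL(y/K)+nt\log K+\tau(E)\log^+s_t(y^n).
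\]
Divide by $n$, and let $n\to\infty$, $t\to0$ and $K\to\infty$ in this order. We find
$L(y^n)=o(n)$. By (B2) and (B3), $\beta(y,E)$ is concentrated on the closed unit disc.

Conversely, suppose it is, and let $r'>1$. By \eqref{outside} and (B1), the projection
$F(y/r')$, formed in $E\CN E$, is zero. So $\rho(y^n)\le r'$ by
Theorem~\ref{riccati}(b). This proves (i). In case (ii), (B3) shows that $y^{-1}$ exists
and $L(y^{-1})<\infty$, and we apply (i) to $y^{-1}$.
\end{proof}

In the next two lemmas, $x,x',a\in\NT$ satisfy $L(x),L(x')<\infty$ and $ax=x'a$, and
$E$ is a finite $x$-invariant projection.

\begin{lemma}\label{compare}
Suppose that $\beta(x,E)$ is concentrated on $\{|z|\ge r\}$, and that $E'$ is a
projection with $\rho((1-E')x'^n)<r$. Then $(1-E')aE=0$.
\end{lemma}

\begin{proof}
For every $n$ we have $(1-E')aE=(1-E')x'^na(xE)^{-n}$. The right-hand side tends to $0$
by Lemma~\ref{radius}(ii).
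\end{proof}

\begin{lemma}\label{exact}
Let $E_0$ be the largest subprojection of $E$ with $aE_0=0$, and let $E'=\ell(aE)$. Then
$E_0$ is $x$-invariant, $E'$ is finite and $x'$-invariant, and
\[
\beta(x,E)=\beta(x,E_0)+\beta(x',E').
\]
\end{lemma}

\begin{proof}
The invariance follows from $ax=x'a$. The operator $aE$ intertwines the compression of
$x$ to $E-E_0$ with $x'E'$. By (B1) and the polar decomposition of $aE$, it therefore
suffices to show the following: if $\tau(1)<\infty$ and $a$ is invertible in $\NT$, then
the Brown measures $\beta,\beta'$ of $x,x'$ agree.

Let $\lambda\in\C$ and $r>r'>r_0>0$. Put $F=F((x-\lambda)/r)$ and
$F'=F((x'-\lambda)/r')$. By Lemma~\ref{compare}, $(1-F')aF=0$, so $\tau(F)\le\tau(F')$.
Applying Lemma~\ref{radius}(i) to $(1-F)(x-\lambda)$, and \eqref{outside} to $F'$, we get
\[
\beta(\{|z-\lambda|>r\})\le\tau(F)\le\tau(F')\le\beta'(\{|z-\lambda|>r_0\}).
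\]
Let $r\to r_0$, and interchange $x$ and $x'$. We see that $\beta$ and $\beta'$ agree on
all closed discs. Hence they are equal.
\end{proof}

The next proposition is known from \cite{HS2} and \cite{DSZ}. We include a proof, since
little remains to be done.

\begin{prop}\label{finite}
Let $L(x)<\infty$, and let $E$ be finite and $x$-invariant. For every Borel set
$B\subseteq\C$ there is an $x$-invariant $P\le E$ with $\beta(x,P)=\beta(x,E)|_B$. It
dominates every $x$-invariant $Q\le E$ for which $\beta(x,Q)$ is concentrated on $B$.
\end{prop}

\begin{proof}
Let $P,Q\le E$ be invariant. Lemma~\ref{exact}, applied to $Q$ with $a=1-P$ and
$x'=(1-P)x$, gives
\begin{equation}\label{modular}
\beta(x,P\vee Q)+\beta(x,P\wedge Q)=\beta(x,P)+\beta(x,Q).
\end{equation}
If $P$ and $Q$ are as in the proposition, then $\beta(x,P\vee Q)$ is concentrated on $B$
and dominated by $\beta(x,E)$. So $\tau(P\vee Q)\le\tau(P)$, and $Q\le P$.

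It remains to prove existence. By \eqref{modular} and (B1), the class of sets $B$ for
which $P$ exists is closed under finite unions and intersections. Since $P$ increases
with $B$, normality of $\tau$ and (B1) show that the class is closed under monotone
limits. If the circle $|z-\lambda|=r$ is null for $\beta(x,E)$, then the class contains
the open disc and its complement. Indeed, with $y=(x-\lambda)E/r$ and working in
$E\CN E$, one can take $E-F(y^*)$ and $F(y)$, respectively. The monotone class theorem
finishes the proof.
\end{proof}

\subsection*{Operators with polynomially decaying singular numbers.}

Let $\CC$ be the set of $x\in\NT$ for which there are $C,\alpha>0$ with
$s_t(x)\le Ct^{-\alpha}$ for all $t>0$. For $x\in\CC$ and a Borel set
$B\subseteq\C\setminus\{0\}$, let $\Pi_x(B)$ be the supremum of all finite $x$-invariant
projections $E$ for which $\beta(x,E)$ is concentrated on $B$. This projection is
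$x$-invariant. Put
\[
\mu_x(B)=\tau(\Pi_x(B)),\qquad F_r(x)=\Pi_x(\{|z|>r\}).
\]
We call $r>0$ \emph{regular} for $x$ if $\mu_x(\{|z|=r\})=0$.

\begin{thm}\label{core}
Let $x,x'\in\CC$.
\begin{itemize}
\item[(i)] If $a\in\NT$ and $ax=x'a$, then $(1-\Pi_{x'}(B))a\Pi_x(B)=0$. In particular,
$\mu_x=\mu_{x'}$ if $a$ is invertible.
\item[(ii)] $\mu_x$ is a measure, finite on each set $\{|z|>r\}$, and $\mu_{x^k}$ is its
image under $z\mapsto z^k$. Moreover $\beta(x,F_r(x))=\mu_x|_{\{|z|>r\}}$, and for regular
$r$,
\[
\rho((1-F_r(x))x^n)\le r.
\]
\item[(iii)] $\mu_x=\mu_{xQ}+\mu_{(1-Q)x}$ for every $x$-invariant projection $Q\in\CN$.
\item[(iv)] $\mu_{x\Pi_x(B)}=\mu_x|_B$.
\end{itemize}
\end{thm}

\begin{proof}
Part (i) follows from Lemma~\ref{exact}.

Call a finite $x$-invariant projection $F$ \emph{$r$-large} if $F\ge F_r(x)$. By
Proposition~\ref{finite} and Lemma~\ref{compare},
\begin{equation}\label{large}
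\rho((1-F)x^n)\le r\quad\Longrightarrow\quad F\text{ is $r$-large}.
\end{equation}
If $F$ is $r$-large and $B\subseteq\{|z|>r\}$, then $\Pi_x(B)$ is the projection which
Proposition~\ref{finite} provides inside $F$. In particular,
\begin{equation}\label{local}
\mu_x=\beta(x,F)\quad\text{on }\{|z|>r\}.
\end{equation}
For general $B$, Proposition~\ref{finite} shows that $\Pi_x(B\cap\{|z|>r\})$ increases
to $\Pi_x(B)$ as $r\to0$.

(ii) Choose $m$ so large that $f(x^m)<\infty$. For every $r>0$, the projection
$F=F(x^m/r^m)$ is $r^m$-large for $x^m$. So $\mu_{x^m}$ is a measure, finite away from
$0$. Suppose that $r^m$ is regular for $x^m$, which excludes only countably many $r$. By
\eqref{outside}, $F=F_{r^m}(x^m)$, and by (i) this projection is $x$-invariant. By (B2),
$\beta(x,F)$ is concentrated on $\{|z|>r\}$. Writing $n=mk+j$ with $0\le j<m$, we see that
$\rho((1-F)x^n)\le r$. Hence $F=F_r(x)$, and $F$ is $r^k$-large for $x^k$ for every $k$.
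Now \eqref{local} shows that $\mu_x$ is a measure with images $\mu_{x^k}$. In particular,
our condition on $r$ is equivalent to regularity for $x$, and (ii) follows.

(iii) Let $r$ be regular, and put $F=F_r(x)$, $x'=(1-Q)x$ and $F'=\ell((1-Q)F)$. By
Lemma~\ref{exact},
\[
\beta(x,F)=\beta(x,F\wedge Q)+\beta(x',F').
\]
Since $(1-F')x'^n=(1-F')(1-Q)(1-F)x^n$, the projection $F'$ is $r$-large for $x'$.
Next, let $E$ be finite and $xQ$-invariant, with $\beta(xQ,E)$ concentrated on
$\{|z|>r\}$. Then $E=\ell(xQE)\le Q$, so $E$ is $x$-invariant and $E\le F$. Thus
$F\wedge Q$ is $r$-large for $xQ$. Apply \eqref{local} three times, and let $r\to0$.

(iv) Put $P=\Pi_x(B)$. From the definition, $\mu_{xP}\ge\mu_x|_B$, and by (iii),
$\mu_{xP}\le\mu_x$. We must show that $\mu_{xP}$ is concentrated on $B$. Let $r$ be
regular for $x^*$, and write $P=P_1\vee P_2$, where
\[
P_1=\Pi_x(B\cap\{|z|>r/2\}),\qquad P_2=\Pi_x(B\cap\{|z|\le r/2\}).
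\]
Each of the finite projections $E$ which define $P_2$ satisfies $\rho(E(x^*)^n)\le r/2$.
So $EF_r(x^*)=0$ by Lemma~\ref{compare}. Hence $P_2\le1-F_r(x^*)$, and
$\rho((xP_2)^n)\le r$ by (ii). By \eqref{large}, $\mu_{xP_2}$ vanishes on $\{|z|>r\}$.

The projection $P-P_2=\ell((1-P_2)P_1)$ is finite. By Lemma~\ref{exact},
$\beta(x,P-P_2)\le\beta(x,P_1)$, and the latter is concentrated on $B$. By (iii),
$\mu_{xP}=\beta(x,P-P_2)$ on $\{|z|>r\}$. Let $r\to0$.
\end{proof}

\section{Invariant projections for elements of $L^p(\CM)$}

From now on, $\CN$, $\theta$ and $\tau$ are as in the introduction. Besides H\"older's
inequality, we use that
\begin{equation}\label{weak}
s_t(x)=t^{-1/p}\|x\|_p,\qquad(x\in L^p(\CM))
\end{equation}
(cf.\ \cite[Lemma~4.8 and Theorem~4.9]{FK}). Thus $L^p(\CM)\subseteq\CC$, and on
$L^p(\CM)$ convergence in measure is the same as convergence in $\|\cdot\|_p$.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
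The automorphism $\theta_s$ multiplies traces, and hence the measures $\beta$, by a
constant. Therefore, for $B\subseteq\C\setminus\{0\}$,
\begin{equation}\label{scale}
\theta_s(\Pi_x(B))=\Pi_{\theta_s(x)}(B)=\Pi_x(e^{s/p}B),\qquad
\mu_x(e^{s/p}B)=e^{-s}\mu_x(B).
\end{equation}
For $B\subseteq\T$, definition \eqref{defnu} reads
$\nu_x(B)=\mu_x(\{r\zeta\mid r>1,\ \zeta\in B\})$. So $\nu_x$ is a finite measure, and
\begin{equation}\label{polar}
\d\mu_x(r\zeta)=p\,r^{-p-1}\,\d r\,\d\nu_x(\zeta).
\end{equation}
In particular, every $r>0$ is regular.

Let $\hat B=\{r\zeta\mid r>0,\ \zeta\in B\}$, and put $P_x(B)=\Pi_x(\hat B)$. By
\eqref{scale} this projection is fixed by $\theta$, so it belongs to $\CM$. Its invariance
properties and the two formulas follow from Theorem~\ref{core}. Suppose that $Q\in\CM$ is
$x$-invariant and $\nu_{(1-Q)x}(B)=0$. Then $\Pi_{(1-Q)x}(\hat B)=0$, and
Theorem~\ref{core}(i) with $a=1-Q$ gives $P_x(B)\le Q$.
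\end{proof}

We shall use the theorem of Brown and Kosaki \cite[Theorem~17]{BK}:
\begin{equation}\label{bk}
a,b\in\NT,\quad ab,ba\in L^1(\CN,\tau)\quad\Longrightarrow\quad\tau(ab)=\tau(ba).
\end{equation}
We also need a standard description of $\tr$.

\begin{lemma}\label{trformula}
If $h\in L^1(\CM)_+$, $a\in\CM$ and $r>0$, then $\tau(a1_{(r,\infty)}(h))=\tr(ah)/r$.
\end{lemma}

\begin{proof}
We may take $r=1$. Let $\varphi=\tr(h\,\cdot\,)$, and let $\Theta=\int_\R\theta_s\,\d s$
be the operator valued weight onto $\CM$. By the construction of $\tr$, we have
$\tau(h^{1/2}bh^{1/2})=\varphi(\Theta(b))$ on the linear domain of $\Theta$, which is an
$\CM$-bimodule. For $b=h^{-1}1_{(1,\infty)}(h)$, direct integration shows that $\Theta(b)$
is the support of $h$. Hence $\tau(h^{1/2}abh^{1/2})=\varphi(a)$. By \eqref{bk}, the
left-hand side equals $\tau(abh)$.
\end{proof}

\begin{remark}\label{examples}
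If $x=u|x|$ satisfies $x^*x=xx^*$, then the $\Pi_x(B)$ are its spectral projections. By
Lemma~\ref{trformula},
\[
\nu_x(B)=\tr(1_B(u)|x|^p),\qquad (B\subseteq\T).
\]
Thus $\nu_h=\delta_1$ for the density $h\in L^1(\CM)$ of a normal state. The $h$-invariant
projections in $\CM$ are those in the centralizer of the state. By \cite{MV}, every
III$_1$-factor with separable predual has a faithful normal state with trivial centralizer.
So a point mass $\nu_x$ does not guarantee a non-trivial invariant projection, even when
$x\ge0$.
\end{remark}

\section{The projections $F_r(x)$ and the powers of $x$}

Let $x\in L^p(\CM)$, and write $F_r=F_r(x)$. These projections decrease, and
$\tau(F_r)=\nu_x(\T)r^{-p}$. Hence there is a unique positive $b\in\NT$ with
$1_{(r,\infty)}(b)=F_r$ for all $r>0$. By \eqref{scale}, $b\in L^p(\CM)$, and by
\eqref{weak}, $\|b\|_p^p=\nu_x(\T)$.

\begin{thm}\label{limit}
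The operators $b_n=(x^n(x^n)^*)^{1/2n}$ converge to $b$ in $L^p(\CM)$.
\end{thm}

Since $\|b_n\|_p^p=\|x^n\|_{p/n}^{p/n}\le\|x\|_p^p$, this theorem, applied to $x$ and to
$x^*$, proves Theorem~\ref{main}(ii).

\begin{proof}
Fix $r>0$, and put $e_n=1_{(r,\infty)}(b_n)$. Then $e_n=x^nv_n$, where
$v_n=(x^n)^*b_n^{-2n}e_n$ has norm at most $r^{-n}$. Also $\|(1-e_n)x^n\|\le r^n$. For
$r'<r<r''$, Theorem~\ref{core}(ii) and Lemma~\ref{radius}(ii) give
\begin{align*}
(1-F_{r'})e_n&=(1-F_{r'})x^nv_n\to0,\\
(1-e_n)F_{r''}&=(1-e_n)x^n(xF_{r''})^{-n}\to0.
\end{align*}
Since $\tau(F_{r'}-F_{r''})$ can be made arbitrarily small, it follows that
\[
e_n-F_r=(1-F_r)e_n-F_r(1-e_n)\to0.
\]
Hence $\psi(b_n)\to\psi(b)$ for every step function
$\psi=\eps\sum_{j=1}^J1_{(j\eps,\infty)}$. Moreover $s_t(b_n-\psi(b_n))\le\eps$ whenever
$t\ge(\|x\|_p/J\eps)^p$, uniformly in $n$, and the same holds for $b$. So $b_n\to b$ in
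measure, and therefore in $L^p(\CM)$.
\end{proof}

\section{The trace formula}

In this section we prove Theorem~\ref{main}(iii). By Theorem~\ref{core}(ii), $\nu_{x^p}$ is
the image of $\nu_x$ under $\zeta\mapsto\zeta^p$. So it suffices to prove:

\begin{thm}\label{lidskii}
For every $x\in L^1(\CM)$, $\ \tr(x)=\int_\T\zeta\,\d\nu_x(\zeta)$.
\end{thm}

\begin{proof}
By \eqref{weak}, $f(x)<\infty$. Let $Y,F,Z,c$ be as in Theorem~\ref{riccati}. By
\eqref{outside}, \eqref{large} and regularity, $F=F_1(x)$. Fix $R=e^s>1$, and let
$Y',F',Z'$ be the images of $Y,F,Z$ under $\theta_s$. Then $Y'=Y(x/R)\ge Y$ and
$F'=F_R(x)\le F$. Put
\[
c'=R\,\theta_s(c)=Y'^{1/2}xZ'.
\]
We will compute $\tau(c'-c)$ in two ways.

\emph{First computation.} The set $\CI=\{a\in\NT\mid\int_1^\infty s_t(a)\,\d t<\infty\}$
is a two-sided ideal in $\NT$, and its bounded elements are integrable. By
Theorem~\ref{riccati}(a), $Y^{1/2}$, $Z$ and $Z'$ all equal $1$ modulo $\CI$. Hence
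$c-x\in\CI$, and
\begin{equation}\label{cint}
c_0:=c-x1_{[0,1]}(|x|)\in L^1(\CN,\tau)\cap\CN.
\end{equation}
Now $c'-c=R\theta_s(c_0)-c_0+x1_{(1,R]}(|x|)$, and $R\theta_s$ preserves $\tau$. Applying
Lemma~\ref{trformula} to the polar decomposition of $x$, we obtain
\begin{equation}\label{first}
\tau(c'-c)=\tau(x1_{(1,R]}(|x|))=\tr(x)\int_1^Rr\cdot r^{-2}\,\d r=\tr(x)\log R.
\end{equation}

\emph{Second computation.} Put $k=Y^{1/2}Z'$. It is a contraction, because $Y\le Y'$, and
$1-k$ is integrable. From $kY'^{1/2}=Y^{1/2}$ we get
\[
kc'=Y^{1/2}xZ'=ck.
\]
The range projection of $k$ is $1-F$. Its kernel projection is
$G=\ell(Z'^{-1}F)=F'+G_0$, where $G_0=\ell(Y'^{1/2}F)$.

Apply Lemma~\ref{exact} to the relation $Y'^{1/2}x=c'Y'^{1/2}$ and the projection $F$. It
shows that $G_0$ is $c'$-invariant, and that
\[
\beta(c',G_0)=\beta(x,F)-\beta(x,F')=\mu_x|_{\{1<|z|\le R\}}.
\]
Since $c'F'=0$, (B4) and \eqref{polar} give
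\begin{equation}\label{second}
\tau(Gc')=\int_{1<|z|\le R}z\,\d\mu_x(z)=\log R\int_\T\zeta\,\d\nu_x(\zeta).
\end{equation}

It remains to compare $c''=(1-G)c'$ with $c$. As $1-k^*k$ is integrable, $k$ has a
generalized inverse $k^+\in\NT$, with $k^+k=1-G$ and $kk^+=1-F$. Put $a=k^+-1$ and
$b=kc''=ck$. Then
\[
ab=(1-k)c'',\qquad ba=c(1-k),\qquad ab-ba=c''-c.
\]
Both products are integrable, so $\tau(c''-c)=0$ by \eqref{bk}. Thus
$\tau(c'-c)=\tau(Gc')$, and the theorem follows from \eqref{first} and \eqref{second}.
\end{proof}

\section{Similarity orbits of normal functionals}

We turn to Theorem~\ref{main}(iv) and Theorem~\ref{cs}. As in \cite{Eb} and
\cite[Section~2]{HS2}, we decrease the norm by successive similarities. By \eqref{weak},
\begin{equation}\label{fnorm}
f(x)=\int_0^\infty\log(1+t^{-2}\|x\|_1^2)\,\d t=\pi\|x\|_1,\qquad(x\in L^1(\CM)).
\end{equation}
So $f$ extends the norm to the orbit of $x$ under the invertible elements of $\CN$. We
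first estimate the infimum over this larger orbit. Then we show that similarities in $\CM$
do equally well.

\begin{lemma}\label{coreinf}
For $x\in L^1(\CM)$,
$\ \inf\{f(gxg^{-1})\mid g\in\CN\text{ invertible}\}\le\pi\nu_x(\T)$.
\end{lemma}

\begin{proof}
For a projection $E$ and $y\in E\NT E$ with $f(y)<\infty$, let $f_*(y)$ be the infimum of
$f(gyg^{-1})$ over the invertible $g\in E\CN E$. We make two observations.

First, if $E_1\le E$ is $y$-invariant, then $f_*(y)$ is at most the sum of the values of
$f_*$ on the two diagonal corners. Indeed, after any block diagonal similarity,
conjugation by $\eps E_1+(E-E_1)$ multiplies the off-diagonal corner by $\eps$. Dominated
convergence applies as $\eps\to0$.

Second, suppose that $Y\in E\CN E$ is positive and invertible in $E\NT E$, and that
$Y^{1/2}y=cY^{1/2}$, where $c\in E\NT E$ and $f(c)<\infty$. Then $f_*(y)\le f(c)$. Indeed,
$y_\eps=(Y+\eps)^{1/2}y(Y+\eps)^{-1/2}$ satisfies
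\[
|y_\eps|^2=|cY^{1/2}(Y+\eps)^{-1/2}|^2+|y\,\eps^{1/2}(Y+\eps)^{-1/2}|^2\to|c|^2,
\]
and $s_{2t}(y_\eps)^2\le s_t(c)^2+s_t(y)^2$.

Now let $0<r=r_0<\dots<r_m=R$, and consider the diagonal corners of $x$ relative to
$F_{r_m}\le\dots\le F_{r_0}\le1$. There are three kinds.
\begin{itemize}
\item For the corner $xF_R$ we have
$f(xF_R)\le\int_0^{\tau(F_R)}\log(1+s_t(x)^2)\,\d t$, which tends to $0$ as $R\to\infty$.
\item The corner $y$ on $F_{r_{i-1}}-F_{r_i}$ has its Brown measure in $\{|z|\le r_i\}$.
For $r'>r_i$, the projection $F(y/r')$ is therefore zero. By Theorem~\ref{riccati}(b) and
the second observation, $f_*(y)\le\tau(F_{r_{i-1}}-F_{r_i})\log(1+r_i^2)$.
\item For the corner $(1-F_r)x$, use $Y(x/r)$ and $c_r=r\theta_{\log r}(c(x))$. This gives
\[
f_*((1-F_r)x)\le\tau(c_r^*c_r)=r\,\tau(c(x)^*c(x)).
\]
The last trace is finite by \eqref{cint}, so the bound tends to $0$ as $r\to0$.
\end{itemize}
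Refine the partition, and let $r\to0$ and $R\to\infty$. The sum of these bounds tends to
$\nu_x(\T)\int_0^\infty t^{-2}\log(1+t^2)\,\d t=\pi\nu_x(\T)$.
\end{proof}

For $x\in L^1(\CM)$ put $\delta(x)=\|\,|x|-|x^*|\,\|_1$. For $0<\delta\le1$ put
$\omega(\delta)=\delta(2+\log(1/\delta))$, and let $\omega(0)=0$.

\begin{lemma}\label{tangent}
Let $x\in L^1(\CM)$ with $\|x\|_1\le1$ and $\delta(x)\le1$. For every invertible $g\in\CN$,
\[
f(gxg^{-1})\ge f(x)-16\,\omega(\delta(x))\log(\|g\|\|g^{-1}\|).
\]
\end{lemma}

\begin{proof}
Put $h=|x|$, $h'=|x^*|$, $\delta=\delta(x)$ and $\Gamma=(1+h^2)^{-1}-(1+h'^2)^{-1}$. Then
$\|\Gamma\|\le1$, and
\[
\Gamma=\frac h{1+h^2}\,(h'-h)\,\frac1{1+h'^2}+\frac1{1+h^2}\,(h'-h)\,\frac{h'}{1+h'^2}.
\]
By \eqref{weak}, $s_{4t}(\Gamma)\le2\min(1,1/t)\,\delta/t$. Integrating over $(0,\delta)$,
$(\delta,1)$ and $(1,\infty)$, we find $\tau(|\Gamma|)\le8\omega(\delta)$.

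Up to a unitary and a scalar factor, $g=e^H$, where $H=H^*\in\CN$ and
$\|H\|\le\log(\|g\|\|g^{-1}\|)$. It therefore suffices to prove that
\begin{equation}\label{jensen}
f(e^Hxe^{-H})\ge f(x)+2\tau(H\Gamma).
\end{equation}
Suppose first that $H$ has finite support. Put $u=(1+x^*x)^{-1/2}$ and $v=xu$, so that
$u^2+v^*v=1$ and $u^2+vv^*=1+\Gamma$. Then
\[
1+|e^Hxe^{-H}|^2=e^{-H}u^{-1}mu^{-1}e^{-H},\qquad m=ue^{2H}u+v^*e^{2H}v.
\]
All factors lie in $\CG$, so $f(e^Hxe^{-H})=f(x)-2\tau(H)+\tau(\log m)$. Jensen's operator
inequality \cite{HP} for the logarithm gives $\log m\ge2(uHu+v^*Hv)$. Hence
$\tau(\log m)\ge2\tau(H)+2\tau(H\Gamma)$, which is \eqref{jensen}.

In general, let $H_i=e_iHe_i$ for a net of finite projections $e_i$ increasing to $1$. Then
$\tau(H_i\Gamma)\to\tau(H\Gamma)$. Also $e^{H_i}xe^{-H_i}\to e^Hxe^{-H}$ in measure, because
$e^{\pm H_i}\to e^{\pm H}$ strongly and $x$ is a limit in measure of elements of
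$L^2(\CN,\tau)$. Choose a sequence along which both limits hold, and use dominated
convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
By Theorem~\ref{core}(i) and Theorem~\ref{main}(ii), $\|SxS^{-1}\|_1\ge\nu_x(\T)$. For the
converse, assume $\|x\|_1\le1$.

Let $y\in L^1(\CM)$ with $\|y\|_1\le1$, and write $\delta=\delta(y)\le2$. Let $e\in\CM$ be
the support of $(|y|-|y^*|)_+$, and put $H=2e-1$. Since $y=|y^*|^{1/2}w|y|^{1/2}$ with a
partial isometry $w\in\CM$, H\"older's inequality gives
\[
\|e^{tH}ye^{-tH}\|_1\le\tfrac12\big(\tr(e^{2tH}|y^*|)+\tr(e^{-2tH}|y|)\big)
=\|y\|_1\cosh2t-\tfrac\delta2\sinh2t.
\]
For $t=\delta/8$, this is at most $\|y\|_1-\delta^2/16$.

Iterate this step, starting from $x_0=x$. We obtain $x_j=S_jxS_j^{-1}$ with $S_j\in\CM$ such
that, with $\delta_j=\delta(x_j)$,
\[
\sum_j\delta_j^2\le16,\qquad\log(\|S_j\|\|S_j^{-1}\|)\le R_j:=3+\sum_{i<j}\delta_i.
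\]
We claim that
\begin{equation}\label{liminf}
\liminf_{j\to\infty}R_j\,\omega(\delta_j)=0.
\end{equation}
This is clear if the $R_j$ are bounded, since $\delta_j\to0$. Otherwise
\[
\sum_j\frac{\delta_j}{R_j\log R_j}\ge\int_3^\infty\frac{\d R}{R\log R}=\infty.
\]
As $\sum_j\delta_j^2<\infty$, for each $\eta>0$ there are infinitely many $j$ with
$\delta_j\le\eta/(R_j\log R_j)$. Since $\omega$ is increasing,
$\limsup R_j\omega(\delta_j)\le\eta$ along these $j$. This proves \eqref{liminf}.

Fix an invertible $g\in\CN$. For large $j$, apply Lemma~\ref{tangent} to $x_j$ and
$gS_j^{-1}$. By \eqref{fnorm},
\[
f(gxg^{-1})\ge\pi\|x_j\|_1-16\,\omega(\delta_j)\big(R_j+\log(\|g\|\|g^{-1}\|)\big).
\]
Hence $f(gxg^{-1})\ge\pi\lim_j\|x_j\|_1$ by \eqref{liminf}. Lemma~\ref{coreinf} now gives
$\lim_j\|x_j\|_1\le\nu_x(\T)$.
\end{proof}

If $x=qxq$ for a projection $q\in\CM$, then the $S_j$ above commute with $q$. So the
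similarities may be taken in $q\CM q$. This leads to an approximate diagonalization of every
normal functional.

\begin{cor}\label{diag}
Let $x\in L^1(\CM)$. Partition $\T$ into arcs $B_1,\dots,B_m$ of length at most $\eps<1$, and
choose $\zeta_i\in B_i$. Then there are an invertible $S\in\CM$ and positive
$h_i\in L^1(\CM)$ with orthogonal supports, such that $\tr(h_i)=\nu_x(B_i)$ and
\[
\Big\|SxS^{-1}-\sum_{i=1}^m\zeta_ih_i\Big\|_1\le\eps\,(\nu_x(\T)+1).
\]
\end{cor}

\begin{proof}
Let $x_1,\dots,x_{m+1}$ be the diagonal corners of $x$ relative to the nest formed by the
projections $P_x(B_1\cup\dots\cup B_i)$ and $1$. By Theorem~\ref{main}(i) and
Theorem~\ref{core}(iii), $\nu_{x_i}=\nu_x|_{B_i}$, where $B_{m+1}=\emptyset$. Given $\eta>0$,
each $x_i$ is similar within its corner to an element $y_i$ with
$\nu_x(B_i)\le\|y_i\|_1\le\nu_x(B_i)+\eta$. Scaling down the off-diagonal corners, we see that
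$\sum_iy_i$ lies in the closure of the orbit of $x$.

For every $y=w|y|\in L^1(\CM)$,
\[
\|y-|y|\|_1^2\le\|y\|_1\,\|(w-1)|y|^{1/2}\|_2^2=2\|y\|_1\big(\|y\|_1-\operatorname{Re}\tr(y)\big).
\]
By Theorem~\ref{lidskii}, $\operatorname{Re}\tr(\bar\zeta_iy_i)\ge\nu_x(B_i)\cos\eps$. Hence
$\|y_i-\zeta_i|y_i|\|_1\le\eps\nu_x(B_i)+o(1)$ as $\eta\to0$. Take $\eta$ small, and let $h_i$
be the multiple of $|y_i|$ with trace $\nu_x(B_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cs}]
Write $y=u|y|$. With the notation of Corollary~\ref{diag}, put $h_i'=1_{B_i}(u)|y|$. Then
$\|y-\sum_i\zeta_ih_i'\|_1\le\eps\|y\|_1$, and $\tr(h_i')=\tr(h_i)$ by
Remark~\ref{examples}.

Discard the indices with $\tr(h_i)=0$. If any remain, enlarge the supports of the $h_i$, and
those of the $h_i'$, to partitions of unity. Since $\CM$ is a $\sigma$-finite factor of type
III, a unitary carries one partition to the other. Apply the theorem of Connes and St\o rmer
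in each corner. It shows that $\sum_i\zeta_ih_i$ and $\sum_i\zeta_ih_i'$ are approximately
unitarily equivalent. As $\eps$ is arbitrary, $y$ lies in the closure of the orbit of $x$.
Finally $\|y\|_1=\nu_y(\T)=\nu_x(\T)$, which is the least norm in this closure by
Theorem~\ref{main}(iv).
\end{proof}

\section{Hyperinvariant subspaces for bounded operators}

For a bounded operator $S$, let $K(S)$ be the support of the strong limit $Y$ of
$(\sum_{k=0}^n(S^k)^*S^k)^{-1}$. A vector $\xi$ satisfies $\sum_k\|S^k\xi\|^2\le C$ if and
only if the rank one operator $\xi\xi^*$ is dominated by $CY$. Hence, in every normal
representation, $K(S)$ is the projection onto the closure of
\[
\Big\{\xi\ \Big|\ \sum_{k=0}^\infty\|S^k\xi\|^2<\infty\Big\}.
\]
We call these vectors \emph{stable} for $S$. Their closure is clearly hyperinvariant.

\begin{proof}[Proof of Theorem~\ref{bounded}]
Write $\varphi=\tr(x\,\cdot\,)$ with $x\in L^1(\CM)$. Then $Tx=xT$. Suppose that $T$ has no
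non-trivial hyperinvariant subspace. Then $K((T-\lambda)/r)\in\{0,1\}$ for all $\lambda\in\C$
and $r>0$. We let $\CM$ act on $L^2(\CN,\tau)$.

Put $F=F_1(x)$ and $G=F_1(x^*)$. By Theorem~\ref{core}(i), $F$ is $T$-invariant and $G$ is
$T^*$-invariant. Moreover $F\wedge(1-G)=0$. Indeed, the Brown measure of $x$ on this invariant
projection is concentrated on $\{|z|>1\}$, while $\rho(x^n(1-G))\le1$.

We claim that $\beta(T,F)$ is concentrated at one point. If not, then for a suitable
$S=(T-\lambda)/r$ the measure $\beta(S,F)$ charges both $\{|z|<1\}$ and $\{|z|>1\}$. By the
first property and \eqref{outside}, applied to $(SF)^*$ in $F\CN F$, the range of $F$ contains
non-zero stable vectors for $S$. So $K(S)=1$.

Since $GS=GSG$, the projection $G$ maps stable vectors for $S$ to stable vectors for $GS$.
The latter are therefore dense in the range of $G$. By Theorem~\ref{riccati}(b), applied to
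$(GS)^*$ in $G\CN G$, and Lemma~\ref{radius}(i), $\beta(S,G)$ is concentrated on
$\{|z|\le1\}$. But $GF$ intertwines $SF$ with $GS$, and it is injective on the range of $F$.
Lemma~\ref{exact} gives $\beta(S,F)\le\beta(S,G)$, which is a contradiction.

Let $\lambda$ be the point just found, or any number if $F=0$. Applying $\theta$, we see that
$\beta(T,F_r(x))$ is concentrated at $\lambda$ for every $r>0$. Fix $k\ge1$, and put
$V=(T-\lambda)^k$ and $y=xV$. Then $y^n=x^nV^n$, so
\[
\rho((1-F_r(x))y^n)\le r\|V\|.
\]
By \eqref{large} and \eqref{local}, $\mu_y=\beta(y,F_r(x))$ on $\{|z|>r\|V\|\}$. On the other
hand, $\rho((VF_r(x))^n)=0$ by Lemma~\ref{radius}(i), and $s_t(x^n)^{1/n}\le\|x\|_1/t$ by
\eqref{weak}. Hence $\rho((yF_r(x))^n)=0$, and $\beta(y,F_r(x))$ is concentrated at $0$.
Letting $r\to0$, we find $\nu_y=0$. By Theorem~\ref{lidskii},
\[
\varphi((T-\lambda)^k)=\tr(y)=0,\qquad(k\ge1).
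\]
This is equivalent to $\varphi(T^k)=\lambda^k\varphi(1)$ for all $k\ge1$.
\end{proof}

\begin{cor}
Let $T$ be an operator in a von Neumann algebra $\CM$, and suppose that $T$ has no non-trivial
hyperinvariant subspace. Then for some $\lambda\in\C$, the operator $T-\lambda$ lies in the
$\sigma$-weak closure of $\{TS-ST\mid S\in\CM\}$.
\end{cor}

\begin{proof}
By Theorem~\ref{bounded}, every normal functional which annihilates $1$ and these commutators
also annihilates $T$. Apply the Hahn--Banach theorem.
\end{proof}

{\small
\begin{thebibliography}{BHL}
\bibitem[AS]{AS} N.~A.~Azamov and F.~A.~Sukochev, A Lidskii type formula for Dixmier traces,
\emph{C. R. Math. Acad. Sci. Paris} {\bf 340} (2005).
\bibitem[BHL]{BHL} L.~Bowen, B.~Hayes and Y.~Lin, A multiplicative ergodic theorem for von
Neumann algebra valued cocycles, \emph{Comm. Math. Phys.} {\bf 384} (2021).
\bibitem[Br]{Br} L.~G.~Brown, Lidskii's theorem in the type II case, in \emph{Geometric methods
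in operator algebras (Kyoto, 1983)}, Pitman Res. Notes Math. {\bf 123} (1986).
\bibitem[BK]{BK} L.~G.~Brown and H.~Kosaki, Jensen's inequality in semi-finite von Neumann
algebras, \emph{J. Operator Theory} {\bf 23} (1990).
\bibitem[Ch]{Ch} T.-K.~Chan, A negative answer to the relative invariant subspace problem for
type II and III factors, arXiv:2612.20029.
\bibitem[CS]{CS} A.~Connes and E.~St\o rmer, Homogeneity of the state space of factors of type
III$_1$, \emph{J. Funct. Anal.} {\bf 28} (1978).
\bibitem[DK]{DK} K.~Dykema and N.~Kalton, Sums of commutators in ideals and modules of type II
factors, \emph{Ann. Inst. Fourier} {\bf 55} (2005).
\bibitem[DSZ]{DSZ} K.~Dykema, F.~Sukochev and D.~Zanin, An upper triangular decomposition
theorem for some unbounded operators affiliated to II$_1$-factors, \emph{Israel J. Math.}
{\bf 222} (2017).
\bibitem[Eb]{Eb} P.~J.~Eberlein, A Jacobi-like method for the automatic computation of
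eigenvalues and eigenvectors of an arbitrary matrix, \emph{J. SIAM} {\bf 10} (1962).
\bibitem[FK]{FK} T.~Fack and H.~Kosaki, Generalized $s$-numbers of $\tau$-measurable operators,
\emph{Pacific J. Math.} {\bf 123} (1986).
\bibitem[Ha]{Ha} U.~Haagerup, $L^p$-spaces associated with an arbitrary von Neumann algebra,
\emph{Colloq. Internat. CNRS} {\bf 274} (1979).
\bibitem[HS1]{HS1} U.~Haagerup and H.~Schultz, Brown measures of unbounded operators affiliated
with a finite von Neumann algebra, \emph{Math. Scand.} {\bf 100} (2007).
\bibitem[HS2]{HS2} U.~Haagerup and H.~Schultz, Invariant subspaces for operators in a general
II$_1$-factor, \emph{Publ. Math. IH\'ES} {\bf 109} (2009).
\bibitem[HP]{HP} F.~Hansen and G.~K.~Pedersen, Jensen's operator inequality, \emph{Bull. London
Math. Soc.} {\bf 35} (2003).
\bibitem[Ka]{Ka} R.~E.~Kalman, A new approach to linear filtering and prediction problems,
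\emph{J. Basic Engineering} {\bf 82} (1960).
\bibitem[Li]{Li} V.~B.~Lidskii, Non-selfadjoint operators with a trace, \emph{Dokl. Akad. Nauk
SSSR} {\bf 125} (1959).
\bibitem[MV]{MV} A.~Marrakchi and S.~Vaes, Ergodic states on type III$_1$ factors and ergodic
actions, \emph{J. Reine Angew. Math.} {\bf 809} (2024).
\bibitem[O]{O} OpenAI, Invariant-projection counterexamples for every irrational rotation,
preprint (2026), github.com/openai/math.
\bibitem[Ro]{Ro} G.-C.~Rota, On models for linear operators, \emph{Comm. Pure Appl. Math.}
{\bf 13} (1960).
\bibitem[Te]{Te} M.~Terp, \emph{$L^p$ spaces associated with von Neumann algebras}, lecture
notes, University of Copenhagen (1981).
\end{thebibliography}}

\end{document}
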